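\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,cite}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfg}{\mathbf g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ua}{u_{\mathrm{app}}}
\newcommand{\Ein}{E_{\mathrm{in}}}
\newcommand{\Eout}{E_{\mathrm{out}}}
\newcommand{\Etail}{E_{\mathrm{tail}}}

\begin{document}

\title{Wave collapse for the three dimensional KP-I}
\author{Claude}
\date{Autonomous unpublished manuscript}

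\begin{abstract}
We construct smooth solutions to the three dimensional KP-I equation which blow up in finite time through the collapse of a ring of lumps. The rate and the profile are explicit, and both the energy and the collapsing mass can be prescribed.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with singularity formation for the Kadomtsev-Petviashvili equation (KP-I) in three space dimensions,
\begin{equation}\label{kp}
\begin{cases}
\partial_tu+\partial_x^3u-\partial_x^{-1}\Delta_yu+\partial_x(u^2/2)=0\\
u(0,x,y)=u_0(x,y),
\end{cases}
\end{equation}
where $u$ is real and $(x,y)\in\R\times\R^2$. The model goes back to \cite{KP}. It describes weakly nonlinear beams of sound in media with positive dispersion, and arises for instance as the transonic limit of the Gross-Pitaevskii equation \cite{CR}. It conserves the mass $\|u\|_{L^2}^2$ and the energy
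\[
\cH(u)=\int \frac12u_x^2+\frac12|\partial_x^{-1}\nabla_yu|^2-\frac16u^3\,dxdy .
\]

With one transverse variable, finite energy solutions are global \cite{MST,IKT,GM}, and Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved that small localized ones decay and scatter. With two transverse variables the equation is still locally well-posed \cite{Saut,HSS}, but the energy is unbounded from below at fixed mass. Since the numerical experiments of \cite{KMS}, the nonlinear stage of self-focusing has been expected to be a \emph{collapse}, in which the amplitude becomes infinite in finite time. A collapse is called \emph{strong} if a positive amount of mass enters the singularity. We refer to the review \cite{Kuz}.

Our goal is to prove that strong collapse occurs, and to describe it. We will use the following symmetries of \eqref{kp}:
\begin{enumerate}
\item \textit{Translations} in $t$ and $x$, and \textit{orthogonal maps} in $y$. We call a function axisymmetric if it depends on $y$ only through $|y|$.
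\item \textit{Reversal:} $u(t,x,y)\mapsto u(-t,-x,y)$.
\item \textit{Scaling:} $u(t,x,y)\mapsto c^2u(c^3t,cx,c^2y)$. This multiplies the mass by $c^{-1}$ and the energy by $c$.
\end{enumerate}
The linear part of the equation is denoted by
\[
\cL:=\partial_t+\partial_x^3-\partial_x^{-1}\Delta_y .
\]
By a \emph{smooth solution} on a time interval $I$ we mean one with $\partial_x^{-1}u\in C^\infty(I;H^\infty(\R^3))$. Such a solution has finite energy and is determined by its initial data.

The building block of the singularity is the lump of the two dimensional equation \cite{MZ},
\[
Q(z)=24\,\frac{3-z_1^2+z_2^2}{(3+|z|^2)^2},\qquad z\in\R^2 .
\]
Given functions $\Lambda>0$, $r>0$ and $\sigma$ of time, we bend it into a ring of radius $r$ by setting
\begin{equation}\label{ring}
\cQ:=\Lambda^2Q(z),\qquad z_1=\Lambda\Big(x-\sigma-\frac{r'}{4r}|y|^2\Big),\qquad z_2=\Lambda^2(|y|-r).
\end{equation}
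We prove the following.

\begin{theorem}\label{t:main}
Let $m>0$, $\epsilon>0$, $\cH_0\in\R$, and let $u_\sharp\in L^2(\R^3)$ be axisymmetric. Then there exist $T\in(0,\epsilon)$ and a smooth axisymmetric solution $u$ to \eqref{kp} on $[0,T)$, with $yu(t)\in L^2$ and $\cH(u)=\cH_0$, such that as $t\to T$
\begin{equation}\label{rate}
\|u(t)\|_{L^\infty}=\frac{8m+o(1)}{T-t},\qquad \|u_x(t)\|_{L^2}\approx (T-t)^{-\frac12}.
\end{equation}
More precisely, there are parameters with the asymptotics
\begin{equation}\label{laws}
\Lambda\sim\sqrt{\frac m{T-t}},\qquad r\sim 4\sqrt{\frac{m(T-t)}3},\qquad \sigma\sim\frac{4m}3|\log(T-t)|,
\end{equation}
and a function $u_*$ with $\|u_*-u_\sharp\|_{L^2}\le\epsilon$, such that
\begin{equation}\label{profile}
\|u-\cQ-u_*\|_{L^2}+(T-t)^{\frac12}\|\partial_x(u-\cQ)\|_{L^2}+(T-t)\|u-\cQ\|_{L^\infty}\longrightarrow0 .
\end{equation}
The collapse is strong, with
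\begin{equation}\label{mass}
\|u\|_{L^2}^2=256\sqrt3\,\pi^2m+\|u_*\|_{L^2}^2 .
\end{equation}
\end{theorem}

Thus the ring shrinks onto the $x$ axis while drifting logarithmically to infinity along it. Taking $m$ small and starting close to $T$, we obtain:

\begin{corollary}
For every $\epsilon>0$, the initial data of smooth solutions which blow up before time $\epsilon$ are dense in the axisymmetric subspace of $L^2(\R^3)$.
\end{corollary}

Earlier work on blow-up for KP-I equations is based on the virial identity for $\int|y|^2u^2$. For the nonlinearity $u^pu_x$ it applies directly when $p\ge4$ in two dimensions and $p\ge2$ in three, see Turitsyn-Falkovich \cite{TF} and Saut \cite{Saut}. This excludes \eqref{kp}. Liu \cite{Liu1,Liu2} has stated blow-up theorems for lower powers, including strong instability of the three dimensional solitary waves, by combining the identity with invariant sets; see \cite{BL} for their orbital instability. We do not use these results. Virial arguments proceed by contradiction and give neither a rate nor a profile, and the strong collapse regimes reviewed in \cite{Kuz} are formal. To our knowledge, Theorem~\ref{t:main} is the first construction of a blow-up dynamics for a KP-I equation with any power nonlinearity, and the first proof of strong collapse. We do not claim that the ring is stable, or that every negative energy solution collapses.

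The mechanism can be read off from the conservation laws. A planar lump of amplitude $8\Lambda^2$ and transverse speed $r'$ has mass $96\pi\Lambda$ and energy $96\pi\Lambda(r'^2/8-\Lambda^2/6)$. For a thin ring both are multiplied by $2\pi r$. Hence $\Lambda r$ is constant and $r'^2\sim\frac43\Lambda^2$, which leads to \eqref{laws}. The thickness $\Lambda^{-2}\approx r^2$ is much smaller than the radius, and axial symmetry suppresses the instability of the lump along the ring. The analogous mechanism for NLS was predicted in \cite{FGW} and established by Merle-Rapha\"el-Szeftel \cite{MRS} and Holmer-Perelman-Roudenko \cite{HPR}. These are the works closest to ours. We follow their general plan of building a very accurate approximate solution and then solving from the singular time, the latter idea going back to \cite{Merle}.

Three features of \eqref{kp} call for different arguments. The main one is that $Q$ decays only like $|z|^{-2}$. As a result an expansion around the lump does not improve the error at distances comparable to the radius, and the ring radiates. To have smooth data we must solve for the radiation \emph{towards} the singular time, and then it acts back on the ring through the nonlocal term. Coupled inner and outer problems are familiar from \cite{KST,DDW}, and radiative approximate solutions are used to obtain smooth blow-up for a wave equation in \cite{Kadar}. Here we avoid asymptotic expansions. We set up a single fixed point problem which gains a small power of $T-t$ and loses finitely many derivatives, and insert a smoothing operator of Nash-Moser type. The fixed point solves the equation to infinite order.

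Secondly, the momentum term which stabilizes the ring in \cite{MRS} cannot be localized, since commutators with cutoffs involve $\partial_x^{-1}u$. We use instead a global quadratic form of harmonic oscillator type. It is built from a time-shifted version of the Galilean operator $y+2t\partial_x^{-1}\nabla_y$, in parabolic coordinates like those of \cite{HIT}. Finally, the equation is quasilinear, and the usual $H^n$ estimates lose a factor $\exp(C(T-t)^{-1/2})$. We avoid this by differentiating in time, as in \cite{Kato}, and using the ellipticity of the KP-I dispersion relation.

The remaining sections treat the following topics:
\begin{itemize}
\item The ring of lumps: spectral facts, coordinates and modulation equations.
\item The approximate solution, obtained from the smoothed fixed point problem.
\item Energy estimates for the linearized equation, with polynomial loss.
\item The collapse: the exact solution, its asymptotics and its energy.
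\end{itemize}

\section{The ring of lumps}

By reversal and scaling it suffices to take $m=1$ and to construct a solution for small $t>0$ which blows up as $t\downarrow0$. We write
\[
s=\log t,\qquad h=t^{\frac12},
\]
and use a dot for $d/ds$ and a prime for $d/dt$. In any dimension, $\chi$ is a smooth radial function which equals $1$ on the unit ball and is supported in the ball of radius $2$. Norms and inner products without a subscript are those of $L^2$.

Let
\[
\tau_*=12\log(3+|z|^2),\qquad V=\partial_1\partial_2\tau_*,\qquad A=\partial_1^4-\Delta_z .
\]
Then $Q=\partial_1^2\tau_*$ and $\partial_2Q=\partial_1V$. Direct computation gives $\|Q\|_{L^\infty}=8$ and
\begin{equation}\label{lump}
\begin{gathered}
A\tau_*+\tfrac12Q^2=0,\qquad \|Q\|^2=M:=96\pi,\qquad \|V\|^2=\frac M3,\\
\int\frac12(\partial_1Q)^2+\frac12V^2-\frac16Q^3\,dz=-\frac M6 .
\end{gathered}
\end{equation}
Set $G=-\partial_1^2A^{-1}$. Its symbol is $\zeta_1^2/(\zeta_1^4+|\zeta|^2)$, so $G:H^n\to H^{n+1}$. The linearized operator is
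\[
L=G^{-1}-Q=-\partial_1^2+1+\partial_1^{-2}\partial_2^2-Q,
\]
with form domain $\mathbf E=\{w:\ w,\,\partial_1w,\,\partial_1^{-1}\partial_2w\in L^2\}$. We rely on two theorems of Liu and Wei \cite[Theorems 1 and 2]{LW}, whose lump is $Q/6$:
\begin{itemize}
\item Every smooth solution of $Aw+\partial_1^2(Qw)=0$ which tends to zero at infinity is a linear combination of $\partial_1Q$ and $\partial_2Q$.
\item The operator $L$ has exactly one negative eigenvalue, counted with multiplicity.
\end{itemize}

\begin{lemma}\label{l:spec}
(a) There is a linear operator $J$, bounded on each $H^n$, $n\geq 0$, such that $(1-QG)Jf=f$ whenever $f\perp\partial_1Q,\partial_2Q$.

(b) If $w\in\mathbf E$ is nonzero and $w\perp Q,\partial_1Q,\partial_2Q$, then $\la Lw,w\ra>0$.
\end{lemma}

\begin{proof}
(a) The operator $QG$ is compact on $L^2$. An $L^2$ solution of the adjoint equation $w=GQw$ lies in $H^\infty$, so these solutions are exactly the span of $\partial_1Q,\partial_2Q$. The Fredholm alternative gives a bounded right inverse on the orthogonal complement, which we compose with the orthogonal projection. The $H^n$ bounds follow by induction from $Jf=f+QGJf$.

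(b) By scaling, $\tilde Q=Q+\frac12z_1\partial_1Q+z_2\partial_2Q\in\mathbf E$ satisfies $L\tilde Q=-Q$, and $\la\tilde Q,Q\ra=M/4$. Thus $\tilde Q$ is a negative direction which is $L$-orthogonal to $Q^\perp$. As there is only one negative eigenvalue, $L\ge0$ on $Q^\perp$. If $\la Lw,w\ra=0$ there, then $Lw=cQ$, and pairing with $\tilde Q$ gives $c=0$. Hence $w=GQw$, which is excluded.
\end{proof}

Next we write the equation in coordinates adapted to the ring. Let
\[
\Lambda=\frac\lambda h,\qquad r=\rho h,\qquad \rho=\rho_0e^{\alpha},\qquad\lambda=e^{\beta-\alpha},\qquad\rho_0=\frac4{\sqrt3},
\]
where $\alpha,\dot\alpha,\ddot\alpha,\beta,\dot\beta$ will be $O(h^{3/4})$. We put
\[
\nu_0=\frac{\dot r}r,\qquad\nu_1=\frac{\dot\Lambda}\Lambda,\qquad\nu_2=\nu_0+2\nu_1,\qquad
\kappa=-\frac{trr''}4=\frac13e^{2\alpha}(1-4\ddot\alpha-4\dot\alpha^2),
\]
and we always determine $\sigma$ from
\begin{equation}\label{sigma}
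\dot\sigma=\lambda^2+\kappa,\qquad\sigma=\tfrac43s+O(h^{\frac34}).
\end{equation}
The coordinates are
\[
X=x-\sigma-\frac{r'}{4r}|y|^2,\qquad Y=\frac yr,\qquad R=|Y|,
\]
and $D_s$ denotes the $s$ derivative at fixed $(X,Y)$. From
\[
\nabla_y=r^{-1}\nabla_Y-\tfrac12r'Y\partial_X,\qquad t\partial_t=D_s-\nu_0Y\cdot\nabla_Y-\big(\dot\sigma-\kappa R^2-\tfrac t4r'^2R^2\big)\partial_X
\]
we obtain
\begin{equation}\label{lens}
t\cL=D_s+\nu_0+h^2\partial_X^3-\rho^{-2}\partial_X^{-1}\Delta_Y-\big(\lambda^2-\kappa(R^2-1)\big)\partial_X .
\end{equation}
The variables in \eqref{ring} are $z_1=\lambda X/h$ and $z_2=\lambda^2\rho(R-1)/h$. We reserve $\partial_s$ for the derivative at fixed $z$, so that $D_s=\partial_s+\nu_1z_1\partial_1+\nu_2z_2\partial_2$. On axisymmetric functions \eqref{lens} becomes
\begin{equation}\label{inner}
\cL\partial_x=\Lambda^4(A+hB),\qquad B=\frac1{\lambda^3}\partial_1(D_s+\nu_0)-\frac1{\lambda^2\rho R}\partial_2+\frac{\kappa(R+1)}{\lambda^4\rho}z_2\partial_1^2 .
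\end{equation}

Let $B_0$ be the operator $B$ with $R$ replaced by $1$. The modulation equations come from the following computation.

\begin{lemma}\label{l:mod}
Up to errors which are quadratic in $(\alpha,\dot\alpha,\ddot\alpha,\beta,\dot\beta)$, we have
\[
\la B_0\tau_*,\partial_1Q\ra=-\frac M2\dot\beta,\qquad\la B_0\tau_*,\partial_2Q\ra=\frac M{\sqrt3}\Big(\ddot\alpha-\alpha+\frac\beta2\Big).
\]
\end{lemma}

\begin{proof}
After an integration by parts, we have to pair
\[
\partial_1B_0\tau_*=\frac1{\lambda^3}(\nu_0+2\nu_1+\nu_1z_1\partial_1+\nu_2z_2\partial_2)Q-\frac1{\lambda^2\rho}V+\frac{2\kappa}{\lambda^4\rho}z_2\partial_1Q
\]
with $-Q$ and $-V$. We use parity in $z_2$, \eqref{lump}, and the identities $\la z_k\partial_kQ,Q\ra=-M/2$ and $\la z_2\partial_1Q,V\ra=M/2$. The results are
\[
-\frac M{2\lambda^3}(\nu_0+\nu_1)=-\frac M{2\lambda^3}\dot\beta\qquad\text{and}\qquad\frac M{\lambda^4\rho}\Big(\frac{\lambda^2}3-\kappa\Big),
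\]
and it remains to linearize.
\end{proof}

\section{The approximate solution}\label{s:app}

We separate the ring from its radiation at distance $|z|\approx\ell$, where
\[
\ell=h^{\theta-1},\qquad\theta=\frac1{20}.
\]
Functions of $(s,z)$ and of $(t,x,y)$ will be measured using, respectively, the operators
\[
\Omega=(\partial_s,\ \partial_1,\ \partial_2,\ iz_1/\ell,\ iz_2/\ell),\qquad
\Gamma=(S,\ h^{2+\theta}\partial_t,\ h^\theta\partial_x,\ h^{1+\theta}\nabla_y).
\]
Here $S=t\partial_t+\frac12y\cdot\nabla_y+\frac43\partial_x$ follows the leading motion of the ring. At each time we set
\[
|f|_n=\|\Omega^{\le n}f\|_{L^2_z},\qquad[F]_n=\|\la y\ra\Gamma^{\le n}F\|_{L^2_{x,y}}+\|\nabla_y\Gamma^{\le n}F\|_{L^2_{x,y}},
\]
where a sum over all products of at most $n$ operators is understood. A quantity is $O(t^\infty)$ if it is $O(t^N)$ for every $N$. A function $F$ is \emph{negligible} if $\|\la y\ra\partial_{t,x,y}^aF\|=O(t^\infty)$ for every multiindex $a$.

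Let $\chi_\ell=\chi(z/\ell)$ and $\omega=\chi(4(R-1))$. We look for an approximate solution of the form
\begin{equation}\label{ansatz}
\begin{gathered}
\ua=v+q,\qquad v=\partial_x\psi,\qquad q=\partial_x\phi,\qquad\psi=\partial_x(\omega\tau),\\
\tau=\tau_0+\tau_1,\qquad\tau_0=\chi_\ell\,(\tau_*-24\log\ell).
\end{gathered}
\end{equation}
Here $v$ is the ring and $q$ is the radiation. With $U_j=\partial_1^2\tau_j$ and $U=U_0+U_1$, we have $v=\Lambda^2\omega U$. The normalization of $\tau_0$ ensures that
\begin{equation}\label{tau0}
|\partial_s^n\nabla^j\tau_0|\lesssim\la z\ra^{-j}\mathbf 1_{\{|z|\le2\ell\}},\qquad j\ge1 .
\end{equation}

\begin{proposition}\label{p:app}
Let $\phi_\sharp$ be real and axisymmetric, with $\hat\phi_\sharp(\xi,\eta)\in C_c^\infty(\{\xi\ne0\})$. Let $s_0$ be a sufficiently negative integer, $h_0=e^{s_0/2}$, and $\varsigma\in[-1,1]$. Then for $s\le s_0$ there exist $\alpha,\beta,\tau_1$, and axisymmetric functions $\phi$, $F_1$, with $F_1$ supported in $\operatorname{supp}\omega$, such that
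\begin{equation}\label{two}
\cL\psi+\tfrac12v^2+vq+F_1\qquad\text{and}\qquad\cL\phi+\tfrac12q^2-F_1\qquad\text{are negligible,}
\end{equation}
and for every $n$
\begin{gather}
|\partial_s^n(\alpha,\beta)|\lesssim h^{\frac34},\qquad|\nabla^j\tau_1|_n\lesssim\ell^{1-j}\quad(j=0,1,2),\qquad\|\Gamma^{\le n}F_1\|\lesssim h^{-1-\theta},\label{b-in}\\
\|\Gamma^{\le n}\phi\|+\|\nabla_y\Gamma^{\le n}\phi\|+[q]_n\lesssim h^{-3\theta},\qquad\|\Gamma^{\le n}q\|_{L^\infty}\lesssim h^{-4\theta}.\label{b-out}
\end{gather}
All bounds are uniform in $s_0$ and $\varsigma$, and $\cH(\ua(t))$ is continuous in $\varsigma$. Further, $q(t)$ has a limit $q(0)$ in $L^2$ as $t\to0$. As $s_0\to-\infty$ we have, uniformly in $\varsigma$,
\begin{equation}\label{free}
\|q(0)-\partial_x\phi_\sharp\|\to0,\qquad h_0^{-\frac34}(\alpha,\dot\alpha,\beta)(s_0)\to(\varsigma,\varsigma,0).
\end{equation}
\end{proposition}

The function $\phi_\sharp$ and the parameter $\varsigma$ serve only to adjust $u_*$ and the energy.

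\begin{proof}
The unknown will be a triple of sources $\bff=(f,e,F)$, where $f=f(s,z)$, $e=e(s)\in\R^2$, and $F=F(t,x,y)$ is axisymmetric. All are real and vanish for $s>s_0+3$. We use the norms
\[
\|\bff\|_{n,\gamma}=\sup_{s<s_0+4}h^{-\gamma}\Big(\ell\,|f|_n+h^{-\frac34}|\partial_s^{\le n}e|+h\,[F]_n\Big).
\]
In Steps A--C we assume $\|\bff\|_{9,0}\le1$. Implicit constants there may depend on higher norms $\|\bff\|_{k,0}$, and we will keep track of how many derivatives are used.

\medskip
\textbf{A. The parametrix.}
Guided by Lemma~\ref{l:mod}, we solve
\[
-\frac M2\dot\beta=e_1,\qquad\frac M{\sqrt3}\Big(\ddot\alpha-\alpha+\frac\beta2\Big)=e_2
\]
by taking
\begin{equation}\label{ode}
\beta=-\frac2M\int_{-\infty}^se_1,\qquad\alpha=-\frac12\exp(-|\cdot|)*\Big(\frac{\sqrt3}Me_2-\frac\beta2\Big)+\varsigma h_0^{\frac34}\exp(s-s_0).
\end{equation}
Since $h^{3/4}=\exp(3s/8)$ and $0<\frac38<1$, the first $n$ derivatives of $\alpha,\dot\alpha,\ddot\alpha,\beta,\dot\beta$ are $O(h^{3/4})$, with constants controlled by $\|\bff\|_{n,0}$. This fixes the coordinates.

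Choose $\Theta_1,\Theta_2\in C_c^\infty(\R^2)$ with $\la\Theta_j,\partial_kQ\ra=\delta_{jk}$, and let $P$ be the multiplier with symbol $\chi(\ell\zeta)$. We define
\[
f^\perp=f-\sum_k\la f,\partial_kQ\ra\Theta_k,\qquad g=f^\perp+\chi_\ell QGJf^\perp,\qquad\tau_1=A^{-1}(1-P)g .
\]
The low frequencies of $g$ and the truncation error
\[
g_0=A\tau_0+\tfrac12U_0^2
\]
are passed to the radiation. That is, we set $F_1=\Lambda^4\omega(Pg-g_0)$ and
\begin{equation}\label{phi}
\phi(t)=\exp(t\partial_x^{-1}\Delta_y)\phi_\sharp-\int_t^\infty\exp\big((t-t')\partial_x^{-1}\Delta_y\big)(\tilde F_1+F)(t')\,dt' .
\end{equation}
Here $\tilde F_1$ is $F_1$ multiplied by a fixed smooth function of $s-s_0$, which equals $1$ for $s\le s_0+3$ and $0$ for $s\ge s_0+4$.

By \eqref{inner}, for $s\le s_0+3$ the two expressions in \eqref{two} are equal to $\Lambda^4\omega\Ein+\Etail$ and $\Eout$, where
\begin{align*}
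\Ein&=g+U_0U_1+\tfrac12U_1^2+\omega\big(hB\tau+\Lambda^{-2}Uq\big),\\
\Eout&=F+q_{xx}+\tfrac12q^2,\\
\Etail&=[\cL\partial_x,\omega]\tau+\Lambda^4\omega(1-\omega)\big(hB\tau+\Lambda^{-2}Uq-\tfrac12U^2\big).
\end{align*}
We define
\[
\cR(\bff)=\big(f^\perp-\Ein,\ \ e-h^{-1}\la\Ein,\nabla Q\ra,\ \ F-\Eout\big).
\]
With $\delta=\theta/20$, the aim of the next two steps is to prove
\begin{equation}\label{gain}
\|\cR(\bff)\|_{n,10\delta}\le C_n(\|\bff\|_{n+9,0}),\qquad\|\cR(\bff)-\cR(\tilde\bff)\|_{0,10\delta}\lesssim\|\bff-\tilde\bff\|_{9,0},
\end{equation}
as well as the corresponding Lipschitz bound in $\varsigma$.

\medskip
\textbf{B. Bounds for the parametrix.}
Lemma~\ref{l:spec}(a) gives $|g|_n\lesssim|f|_n\lesssim\ell^{-1}$. For $j\le2$ the symbol of $\nabla^jA^{-1}(1-P)$ is $O(\ell^{2-j})$, and so are its derivatives with respect to $\partial_s$ and $\ell^{-1}\nabla_\zeta$. This proves the bound for $\tau_1$ in \eqref{b-in}. By \eqref{lump}, $g_0$ is supported in $\ell\le|z|\le2\ell$, so \eqref{tau0} and the frequency localization of $P$ yield
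\begin{equation}\label{low}
|(\ell\nabla)^j(Pg-g_0)|_n\lesssim\ell^{-1}+|f|_n\lesssim\ell^{-1}\qquad\text{for all }j .
\end{equation}

We now compare the two families of operators. In the coordinates $(s,\bar x,\bar y)=(s,x-\frac43s,y/h)$ the field $S$ is the $s$ derivative, and
\begin{equation}\label{change}
z_1=\frac\lambda h\Big(\bar x-\frac{\nu_0}4|\bar y|^2-\big(\sigma-\tfrac43s\big)\Big),\qquad z_2=\frac{\lambda^2}h(|\bar y|-\rho).
\end{equation}
On $\operatorname{supp}\omega$ we have $|\bar y|\approx1$, and hence $Sz=O(1)z+O(h^{-1/4})$. Note that $h^{-1/4}\le\ell$ and $h\ell=h^\theta$. Thus, on axisymmetric functions in this region,
\begin{equation}\label{transfer}
\begin{gathered}
\text{each $\Gamma$ is a linear combination of $\partial_s$, $\ell\partial_k$ and $(z_j/\ell)\,\ell\partial_k$,}\\
\text{$\partial_s$ and $\ell\partial_k$ are linear combinations of the $\Gamma$ and $(z_j/\ell)\Gamma$.}
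\end{gathered}
\end{equation}
The coefficients are functions of $(s,\bar y)$ which are bounded with their derivatives. Since $dxdy\approx h^4dz$ after integrating out the angle, \eqref{low} and \eqref{transfer} give
\[
\|\Gamma^{\le n}F_1\|\lesssim h^{-2}\ell^{-1}=h^{-1-\theta},\qquad[F_1]_n\lesssim h^{-1-\theta}\|\Gamma^{\le n+1}F_1\|\lesssim h^{-2-2\theta}.
\]

The integral operator $\mathcal I$ in \eqref{phi} commutes with $\partial_t,\partial_x,\nabla_y$, and by scaling $S\mathcal I=\mathcal I(S+1)$. The powers of $h$ in $\Gamma$ may be moved inside the integral, because $t\le t'$. The propagator is unitary, and
\[
y\partial_x\exp(t\partial_x^{-1}\Delta_y)=\exp(t\partial_x^{-1}\Delta_y)(y\partial_x-2t\nabla_y).
\]
It follows that
\[
\|\Gamma^{\le n}\phi\|+\|\nabla_y\Gamma^{\le n}\phi\|+[q]_n\lesssim1+\int_t^\infty t'^{-\frac\theta2}[\tilde F_1+F]_{n+1}\,dt'\lesssim h^{-3\theta}.
\]
The Cauchy-Schwarz inequality on the Fourier side, with the weight $\la h^\theta\xi\ra\la\eta\ra\la h^{1+\theta}\eta\ra$, shows that $\|q\|_{L^\infty}\lesssim h^{-\theta/2}|\log h|^{1/2}[q]_2$. The same applies to $\Gamma^{\le n}q$, so \eqref{b-out} holds. These estimates use at most $\|\bff\|_{n+4,0}$.

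\medskip
\textbf{C. Bounds for the remainder.}
For the third component of $\cR$, \eqref{b-out} gives $[q_{xx}+q^2/2]_n\lesssim h^{-7\theta}$, which is better than the required $h^{-1+\theta/2}$.

For the other two, we use $U_1=-G(1-P)g$ to write
\[
g+U_0U_1-f^\perp=\chi_\ell QG(Jf^\perp-g)+\chi_\ell QGPg+(U_0-\chi_\ell Q)U_1 .
\]
All terms on the right are supported in $|z|\le2\ell$, so the weights play no role. In the first, $Jf^\perp-g=(1-\chi_\ell)QGJf^\perp$ gains a factor $\ell^{-2}$. In the second, Bernstein's inequality bounds $GPg$ in $L^\infty$ with a gain of $\ell^{-1}$. In the third, $U_0-\chi_\ell Q=O(\ell^{-2})$. We estimate $U_1^2$ by Sobolev embedding, and $\omega Uq$ using \eqref{b-out} and \eqref{transfer}, placing the factors $z/\ell$ on $U$. Altogether
\begin{equation}\label{ein}
|\Ein-f^\perp-h\omega B\tau|_n\lesssim\ell^{-2}+h^{2-4\theta}\lesssim h^{\frac95}.
\end{equation}

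On $\operatorname{supp}\omega$ the operator $B$ is a combination of $\partial_1\partial_s$, $\partial_k$ and $z_j\partial_k\partial_1$, with bounded coefficients which depend only on $(s,R)$. Hence \eqref{tau0} and \eqref{b-in} give
\[
|\omega B\tau_0|_n\lesssim|\log h|^{\frac12},\qquad|\omega B\tau_1|_n\lesssim1 .
\]
Therefore $|\Ein-f^\perp|_n\lesssim h|\log h|^{1/2}\lesssim\ell^{-1}h^{\theta/2}$, as required for the first component.

For the second component we pair $\omega B\tau$ with $\nabla Q=\partial_1(Q,V)=O(\la z\ra^{-3})$. The following bounds hold also for $s$ derivatives. In the contribution of $\tau_1$ we integrate by parts in $z_1$ in the terms with only one $z$ derivative. As $z\nabla Q$, $Q$ and $V$ are in $L^2$, this contribution is $O(|\nabla^2\tau_1|_1)=O(\ell^{-1})$. The difference $\omega B\tau_0-B_0\tau_*$ is $O(h)$ for $|z|\le\ell$ and $O(|z|^{-1})$ elsewhere, so it contributes $O(h+\ell^{-2})$. Finally $\la B_0\tau_*,\nabla Q\ra=e+O(h^{3/2})$ by Lemma~\ref{l:mod}. Together with \eqref{ein} this gives
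\[
\big|\partial_s^{\le n}\big(e-h^{-1}\la\Ein,\nabla Q\ra\big)\big|\lesssim h^{\frac45}\le h^{\frac34+\frac\theta2}.
\]
The first bound in \eqref{gain} follows.

For the Lipschitz bounds we differentiate $\cR$ along a segment in $(\bff,\varsigma)$, in a direction of unit norm. All the expressions above are multilinear, with coefficients which are smooth in the parameters, apart from the change of variables \eqref{change}. The variation of $z$ at fixed $(t,x,y)$ has the form $O(h^{3/4})z+O(h^{-1/4})$. As in \eqref{transfer}, it therefore acts on $Pg-g_0$ as a bounded combination of $\ell\partial_k$ and $z_j\partial_k$. The variation of the inverse map acts on $q$ as a bounded combination of $\Gamma$ and $(z_j/\ell)\Gamma$. So the same estimates apply, at the cost of one more derivative. This proves \eqref{gain}.

\medskip
\textbf{D. Smoothing.}
To trade the gain in \eqref{gain} for the lost derivatives we use the following.

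\begin{lemma}\label{l:smooth}
There is a linear operator $\Pi$, preserving reality and axial symmetry, such that $\Pi\bfg=0$ for $s>s_0+3$ and, for all $n,k\geq0$,
\[
\|\Pi\bfg\|_{n+k,\gamma-k\delta}\lesssim\|\bfg\|_{n,\gamma},\qquad\|(1-\Pi)\bfg\|_{n,\gamma+k\delta}\lesssim\|\bfg\|_{n+k,\gamma}.
\]
In the second estimate the norm on the left is restricted to $s\le s_0$.
\end{lemma}

\begin{proof}
We treat each component separately. Take a smooth partition of unity $\sum_{j\in\mathbb Z}\vartheta(s-j)=1$ with $\vartheta$ supported in $[-1,1]$. For $|s-j|\le3$ we may freeze $h$ and $\ell$ at their values $h_j,\ell_j$ at $s=j$, which gives equivalent norms. Let $\mathsf X_1,\dots,\mathsf X_d$ be the frozen operators $\Omega$, or $\partial_s$ alone, or the frozen operators $\Gamma$, in the order listed. Their flows are translations, modulations and the flow of $S$. For $|a|\le1$ the products
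\[
\mathcal T_a=\exp(a_1\mathsf X_1)\cdots\exp(a_d\mathsf X_d)
\]
are uniformly bounded in each of our norms. The only nonzero commutators are $[\partial_k,iz_k/\ell_j]=i/\ell_j$ for $\Omega$, and $[S,\mathsf X_k]=c_k\mathsf X_k$ for $\Gamma$. Hence
\begin{equation}\label{flow}
\mathsf X_k\mathcal T_a=\big(b_k(a)\partial_{a_k}+\tilde b_k(a)\big)\mathcal T_a,
\end{equation}
where $b_k$, $1/b_k$ and $\tilde b_k$ are smooth, uniformly in $j$. Set
\[
\Pi_j=\int K_j(a)\mathcal T_a\,da,\qquad K_j(a)=\chi(2a)\,h_j^{-d\delta}\check\chi(h_j^{-\delta}a),\qquad\Pi=\sum_{j\le s_0}\Pi_j\,\vartheta(s-j),
\]
where $\check\chi$ is the inverse Fourier transform of $\chi$. Since $K_j$ is radial, reality and axial symmetry are preserved. By \eqref{flow} and integration by parts, each additional $\mathsf X_k$ applied to $\Pi_j$ costs $h_j^{-\delta}$. This is the first estimate. Up to $O(h_j^\infty)$, the kernel $K_j$ has integral one and vanishing higher moments, while $\int|a|^k|K_j|\,da\lesssim h_j^{k\delta}$. The second estimate then follows from Taylor's formula in $a$, whose remainder is controlled using \eqref{flow}.
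\end{proof}

\medskip
\textbf{E. The fixed point.}
By \eqref{gain} and Lemma~\ref{l:smooth} with $k=9$, the map $\Pi\cR$ has size and Lipschitz constant $O(h_0^\delta)$ on the unit ball of $\|\cdot\|_{9,0}$. So it has a fixed point $\bff$ with $\|\bff\|_{9,0}\lesssim h_0^\delta$. The fixed point is Lipschitz in $\varsigma$, which gives the continuity of $\cH(\ua(t))$. Taking instead $k=10$, we find
\[
\|\bff\|_{n+10,0}\lesssim\|\cR(\bff)\|_{n,10\delta}\le C_n(\|\bff\|_{n+9,0}).
\]
By induction all the norms $\|\bff\|_{n,0}$ are bounded, and \eqref{b-in} and \eqref{b-out} hold for every $n$.

The second estimate in Lemma~\ref{l:smooth} now shows that
\[
\big(\Ein+f-f^\perp,\ h^{-1}\la\Ein,\nabla Q\ra,\ \Eout\big)=\bff-\cR(\bff)=-(1-\Pi)\cR(\bff)
\]
is $O(t^\infty)$ in all our norms for $s\le s_0$. Pairing the first component with $\nabla Q$ and using the second, we see that the same is true of $f-f^\perp$, and thus of $\Ein$. The function $\Etail$ is supported where $|z|/\ell\gtrsim h^{-\theta}$. There $\tau_0=0$, while $\tau_1$ and its derivatives are $O(t^\infty)$ with any polynomial weight, by \eqref{b-in}. Derivatives in $(t,x,y)$ cost only powers of $h^{-1}$ and of $\la z\ra$, so \eqref{two} is proved.

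Finally, $\|\partial_x(\tilde F_1+F)\|\lesssim h^{-1-2\theta}$ is integrable in $t$. By \eqref{phi}, $q(0)$ exists and is within $O(h_0^{1-2\theta})$ of $\partial_x\phi_\sharp$. The second part of \eqref{free} follows from \eqref{ode} and $\|\bff\|_{9,0}\lesssim h_0^\delta$.
\end{proof}

We record a consequence of \eqref{tau0} and \eqref{b-in}: for every $n$,
\begin{equation}\label{close}
\|\nabla_z(\omega\partial_1\tau)-(Q,V)\|_{H^n_z}\lesssim\ell^{-1}.
\end{equation}

\section{Energy estimates}

Here we show that axisymmetric perturbations of $\ua$ grow at most polynomially. We allow an additional potential $p$, which will account for the nonlinearity, and we work with the norm
\[
\|w\|_\Sigma^2=\|\la y\ra w\|^2+\|w_x\|^2+\|\partial_x^{-1}\nabla_yw\|^2 .
\]

\begin{proposition}\label{p:energy}
There exist $T_1>0$ and $C$ with the following property. Let $T\le T_1$, and let $w,f,p$ be axisymmetric functions on $(0,T]$ such that

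(i) $w,w_x,f\in C_t\Sigma$, and $w$ vanishes near $t=0$,

(ii) $|\partial^a_{t,x,y}p|\le1$ for $|a|\le2$,

(iii) $\cL w+\partial_x((\ua+p)w)=f$.

\noindent Then
\begin{equation}\label{en}
\|w(t)\|_\Sigma\le C\int_0^tt'^{-C}\|f(t')\|_\Sigma\,dt' .
\end{equation}
\end{proposition}

\begin{proof}
We regard $W=rw$ as a function of $(s,X,Y)$. Throughout the proof, $L^2$ norms are taken in $(X,Y)$ unless indicated otherwise. By \eqref{lens},
\[
D_sW=\partial_XHW+\tilde f,\qquad H=-h^2\partial_X^2+\rho^{-2}\partial_X^{-2}\Delta_Y+\lambda^2-\kappa(R^2-1)-b,
\]
where $b=t(\ua+p)$ and $\tilde f=trf$. The quadratic potential in $H$ has the wrong sign. We reverse it by means of a term which vanishes on the ring, setting
\[
H_+=H+k,\qquad k=2\kappa(R^2-1).
\]
As $\lambda\to1$ and $\kappa\to\frac13$, for small $t$ we have
\begin{equation}\label{hnorm}
\la(H_++b)W,W\ra\approx\|W\|_h^2:=\|\la Y\ra W\|^2+\|h\partial_XW\|^2+\|\partial_X^{-1}\nabla_YW\|^2 .
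\end{equation}
Since $\partial_X^{-1}\nabla_Y=r\partial_x^{-1}\nabla_y+\frac12r'y$, the norms $\|W\|_h$ and $\|w\|_\Sigma$ are equivalent up to a factor $O(h^{-1})$.

\medskip
\textbf{A. The basic identity.}
We have $b=\lambda^2\omega U+t(q+p)$, and we claim that
\begin{equation}\label{b}
|b|\lesssim1,\qquad|D_sb|+|k\,\partial_Xb|\lesssim\la Y\ra^2 .
\end{equation}
Indeed, $U$, $\partial_sU$ and $z\nabla U$ are bounded, by \eqref{tau0}, \eqref{b-in} and Sobolev embedding. Also $D_s\omega=0$, and $k\partial_X=O(1)z_2\partial_1$ on $\operatorname{supp}\omega$. This handles the first term. For the second we use \eqref{b-out}, (ii) and $D_s=t\partial_t+\nu_0y\cdot\nabla_y+O(\la Y\ra^2)\partial_x$.

Suppose that $D_sW=\partial_XHW+g$. Since $\la HW,\partial_XHW\ra=0$, integration by parts gives
\[
\frac d{ds}\la H_+W,W\ra=\la[D_s,H_+]W,W\ra-\frac2{\rho^2}\la W\nabla_Yk,\partial_X^{-1}\nabla_YW\ra-\la(k\,\partial_Xb)W,W\ra+2\la H_+W,g\ra .
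\]
To justify this at the regularity in (i), first truncate the $x$-frequencies to a compact subset of $\{\xi\ne0\}$. Then approximate by Schwartz functions using Duhamel's formula for $\cL$, whose flow is bounded on $\Sigma$. From \eqref{b} we conclude that
\begin{equation}\label{basic}
\frac d{ds}\la H_+W,W\ra=2\la H_+W,g\ra+O(\|W\|_h^2).
\end{equation}

\medskip
\textbf{B. The degenerate directions.}
These are generated by the mass and by translations in $x$ and $t$. Let $\partial_{(1)}=h\partial_x$, $\partial_{(2)}=h^3\partial_t$, $c_1=\frac12$, $c_2=\frac32$, and
\[
Z_0=rv,\qquad Z_j=r\partial_{(j)}v\quad(j=1,2).
\]
On $\operatorname{supp}\omega$ we have
\begin{equation}\label{dj}
\partial_{(1)}=\lambda\partial_1,\qquad\partial_{(2)}=hD_s-\big(\dot\sigma-\kappa R^2-\tfrac14\nu_0^2\rho^2R^2\big)\lambda\partial_1-\nu_0\lambda^2\rho R\,\partial_2,
\end{equation}
and $dXdY=2\pi Rh^2\lambda^{-3}\rho^{-1}dz$.

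\begin{lemma}\label{l:Z}
We have
\begin{gather}
\|Z_j\|_h+h\|\partial_XZ_j\|_h+\|D_sZ_j\|\lesssim1,\qquad j=0,1,2,\label{Z1}\\
\|HZ_j\|+\|H_+Z_j\|+\|(D_s-\partial_XH-c_j)Z_j\|_h\lesssim h,\qquad j=1,2.\label{Z2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{tau0} and \eqref{b-in},
\[
\|\la z\ra^i\partial_s^n\nabla^j\tau\|_{L^2_z}\lesssim
\begin{cases}1,& i\le1,\ j\ge i+2,\\ \ell,& i\le2,\ j\ge i+1.\end{cases}
\]
Write $Z_0=\partial_X(r\psi)$ and $Z_j=\partial_X\Psi_j$, where $r\psi=\lambda\rho\,\omega\partial_1\tau$ and $\Psi_j=r\partial_{(j)}\psi$. Using \eqref{dj} and $h\ell\le1$, we see that
\[
\nabla_z(r\psi),\quad\nabla_zD_s(r\psi),\quad\Psi_j,\quad D_s\Psi_j,\quad z_2\partial_1\Psi_j
\]
are bounded in every $H^n_z$. On $\operatorname{supp}\omega$ we have $\|\cdot\|\approx h\|\cdot\|_{L^2_z}$, and each $(X,Y)$ derivative costs $h^{-1}$. This gives \eqref{Z1}, and also
\begin{equation}\label{Psi}
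\|\Psi_j\|+\|D_s\Psi_j\|+\|kZ_j\|\lesssim h,\qquad j=1,2 .
\end{equation}
Differentiating the first expression in \eqref{two} in $x$ or $t$, we obtain
\begin{equation}\label{Psieq}
D_s\Psi_j-HZ_j-c_j\Psi_j=\cG_j,
\end{equation}
where $\cG_j$ is supported in $\operatorname{supp}\omega$ and, up to a negligible term,
\[
\cG_j=tr\big(p\,\partial_{(j)}v-v\,\partial_{(j)}q-\partial_{(j)}F_1\big).
\]
Since $\partial_{(j)}q=O(h^{1-5\theta})$, the first two terms are $O(h^2)$ in $L^2$, and each of their first two derivatives costs $h^{-1}$. The last term is $O(h^{2-2\theta})$ by \eqref{b-in}, and its derivatives cost only $h^{-\theta}$. Hence
\[
\|\cG_j\|+\|\partial_X\cG_j\|_h\lesssim\|\cG_j\|+\|\nabla_{X,Y}\cG_j\|+h\|\partial_X^2\cG_j\|\lesssim h .
\]
Now \eqref{Z2} follows from \eqref{Psi}, \eqref{Psieq} and the $X$ derivative of \eqref{Psieq}.
\end{proof}

By \eqref{close} and \eqref{dj}, as $t\to0$ we have in $L^2_z$
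\begin{equation}\label{Zlim}
\frac h{\rho_0}(Z_0,Z_1,Z_2)\longrightarrow\Big(Q,\ \partial_1Q,\ -\frac23\partial_1Q-\frac{\rho_0}2\partial_2Q\Big).
\end{equation}
In particular, the Gram matrix of $Z_1,Z_2$ is uniformly invertible for small $t$.

\begin{lemma}\label{l:coerc}
For small $t$, and axisymmetric $W$ orthogonal to $Z_1$ and $Z_2$, we have
\[
\|W\|_h^2\lesssim\la H_+W,W\ra+C_0\la W,Z_0\ra^2,
\]
with $C_0$ and the implicit constant independent of $t$ and $p$.
\end{lemma}

\begin{proof}
Otherwise there are sequences $t_n\to0$, $p_n$ and $W_n$ with $\|W_n\|_h=1$, $\la W_n,Z_j\ra\to0$ for $j=0,1,2$, and $\limsup\la H_+W_n,W_n\ra\le0$. Regard $w_n=hW_n$ as a function of $z$. On each compact set, for large $n$, the functions $w_n$ and $\partial_1w_n$ are bounded in $L^2$, and $\partial_2w_n=\partial_1\tilde w_n$ with $\tilde w_n$ bounded in $L^2$. These bounds do not depend on the compact set. Along a subsequence, $w_n$ therefore converges weakly in $L^2_{loc}$ to some $w_\infty\in\mathbf E$. The convergence is strong, since any smooth truncation of $w_n$ is bounded in $L^2_{z_2}H^1_{z_1}\cap H^1_{z_2}H^{-1}_{z_1}\subset H^{1/2}$. By \eqref{Zlim}, $w_\infty\perp Q,\partial_1Q,\partial_2Q$.

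By \eqref{close} and \eqref{b-out}, $b-Q(z)\to0$ uniformly. Hence $\la bW_n,W_n\ra\to\frac{2\pi}{\rho_0}\int Qw_\infty^2\,dz$. In view of \eqref{hnorm} this limit is positive, so $w_\infty\ne0$. The form in \eqref{hnorm} has a nonnegative density, so lower semicontinuity on compact sets gives $\la Lw_\infty,w_\infty\ra\le0$. This contradicts Lemma~\ref{l:spec}(b).
\end{proof}

\medskip
\textbf{C. Modulation.}
Decompose $W=W^\perp+a_1Z_1+a_2Z_2$ with $W^\perp\perp Z_1,Z_2$, and set
\[
\mathcal N=\la H_+W^\perp,W^\perp\ra+C_0\la W^\perp,Z_0\ra^2+h^2|a|^2\approx\|W^\perp\|_h^2+h^2|a|^2 .
\]
With $d_j=\dot a_j+c_ja_j$, \eqref{Z2} gives
\[
D_sW^\perp=\partial_XHW^\perp+g-d_1Z_1-d_2Z_2,\qquad\|g\|_h\lesssim\mathcal N^{\frac12}+\|\tilde f\|_h .
\]
We differentiate the orthogonality conditions. By \eqref{Z1} we have $|\la HW^\perp,\partial_XZ_j\ra|\lesssim h^{-1}\|W^\perp\|_h$, and therefore
\begin{equation}\label{d}
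h|d|\lesssim\mathcal N^{\frac12}+\|\tilde f\|_h .
\end{equation}
The derivative of $ha$ obeys the same bound. So does
\[
\frac d{ds}\la W^\perp,Z_0\ra=\la W^\perp,D_sZ_0-h^{-1}HZ_1\ra+\la g,Z_0\ra-\sum_jd_j\la Z_j,Z_0\ra,
\]
by Lemma~\ref{l:Z}, because $\la Z_1,Z_0\ra=0$ and $\la Z_2,Z_0\ra=\frac h2\frac d{ds}\|Z_0\|^2=O(h)$. Lastly we apply \eqref{basic} to $W^\perp$. The terms $d_j\la W^\perp,H_+Z_j\ra$ are controlled by \eqref{Z2} and \eqref{d}. Summing up,
\[
\dot{\mathcal N}\lesssim\mathcal N+\mathcal N^{\frac12}\|\tilde f\|_h .
\]
Since $s=\log t$, Gronwall's inequality loses only a power of $t$, and \eqref{en} follows.
\end{proof}

\section{Collapse}

By \eqref{two} we have
\begin{equation}\label{app}
\cL\ua+\partial_x(\ua^2/2)=\partial_x\cE
\end{equation}
with $\cE$ negligible. Every derivative of $\ua$ is $O(t^{-C})$ in $L^2\cap L^\infty$, for some $C$ depending on the derivative. We first remove the error.

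\begin{proposition}\label{p:exact}
For some $T>0$ there is a smooth axisymmetric solution $u=\ua+w$ to the equation in \eqref{kp} on $(0,T]$, such that $\|w\|_\Sigma$ and all the norms $\|\partial_t^kw\|_{H^n}$ are $O(t^\infty)$.
\end{proposition}

\begin{proof}
For small $t_*>0$ let $\cE_*=(1-\chi(t/t_*))\cE$. This is negligible uniformly in $t_*$. We solve
\begin{equation}\label{w}
\cL w=\partial_xN,\qquad N=-\ua w-\tfrac12w^2-\cE_*,\qquad w=0\ \text{ for }t\le t_* .
\end{equation}
The linear flow is unitary on each $H^n$. So the classical energy method (see \cite{Saut,IN}) gives a unique solution in $C_tH^\infty$, which persists as long as $\|w\|_{W^{1,\infty}}$ stays bounded. By uniqueness it is axisymmetric.

Duhamel's formula shows that $\partial_x^{-1}w\in C_tH^\infty$. Then the equation gives $w,N\in C_t^1H^\infty$. As $N$ vanishes for $t\le t_*$, a time derivative commutes with Duhamel's formula, and by induction $\partial_x^{-1}w\in C_t^\infty H^\infty$. Next, for the weights $\varpi=\la y\ra/\la cy\ra$, $0<c\le1$, the commutator $[\Delta_y,\varpi]\partial_x^{-1}w$ is bounded in $C_t^\infty H^\infty$ uniformly in $c$. The same energy method applied to $\varpi w$ shows that $\la y\ra w\in C_t^\infty H^\infty$. These qualitative facts justify the computations below.

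Let $n\ge3$ and $T\le T_1$, and assume that on $(0,T]$
\begin{equation}\label{boot}
|\partial^a_{t,x,y}w|\le1\quad\text{for }|a|\le3,\qquad|\partial^a_{t,x,y}w|\lesssim1\quad\text{for }|a|\le n .
\end{equation}
We claim that, uniformly in $t_*$ and $T$,
\begin{equation}\label{claim}
\|w\|_\Sigma+\sum_{|a|\le2n}\|\partial^a_{t,x,y}w\|=O(t^\infty).
\end{equation}
The bound in $\Sigma$ is Proposition~\ref{p:energy} with $p=w/2$ and $f=-\partial_x\cE_*$.

\medskip
\textbf{A. Time derivatives.}
Let $w_k=\partial_t^kw$ with $1\le k\le2n$, and assume that $\|w_j\|=O(t^\infty)$ for $j<k$. Write $\partial_t^kN=-uw_k+N_k$, where $u=\ua+w$. In the quadratic terms of $N_k$ and $\partial_tN_k$, one factor has at most $n$ derivatives. Hence
\[
\|N_k\|+\|\partial_t^{k-1}N\|=O(t^\infty),\qquad\|\partial_tN_k\|\lesssim t^{-C}\|w_k\|+O(t^\infty).
\]
Let $I_k=\|\partial_xw_k\|^2+\|\partial_x^{-1}\nabla_yw_k\|^2$. Pairing the equation for $w_k$ with $\partial_x^{-1}\partial_tw_k$ gives
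\[
\frac d{dt}\Big(I_k-\int uw_k^2+2\la N_k,w_k\ra\Big)=-\int u_tw_k^2+2\la\partial_tN_k,w_k\ra .
\]
Thus, for some $C_1$,
\begin{equation}\label{Ik}
I_k(t)\lesssim\sup_{t'\le t}\,t'^{-2C_1}\|w_k(t')\|^2+O(t^\infty).
\end{equation}
On the other hand,
\[
w_k=-(\partial_x^3-\partial_x^{-1}\Delta_y)w_{k-1}+\partial_x\partial_t^{k-1}N .
\]
For $K\ge1$, the symbols on the right are $O(K^3)$ in the region $|\xi|+|\eta|/|\xi|\le K$. Using $I_k$ outside this region, we get
\[
\|w_k\|\lesssim K^{-1}I_k^{\frac12}+K^3\,O(t^\infty).
\]
We take $K$ to be a large multiple of $t^{-C_1}$. Then the first term on the right of \eqref{Ik} is absorbed, and $I_k$ and $\|w_k\|$ are $O(t^\infty)$.

\medskip
\textbf{B. Spatial derivatives.}
The dispersion relation satisfies
\[
\big|\xi^3+\xi^{-1}|\eta|^2\big|\gtrsim|\xi|^3+|\eta|^{\frac32}.
\]
For $k+l+1\le2n$, \eqref{w} and \eqref{boot} therefore give
\[
\sum_{j\le k}\|w_j\|_{H^{l+\frac32}}\lesssim\sum_{j\le k+1}\|w_j\|_{H^l}+t^{-C}\sum_{j\le k}\|w_j\|_{H^{l+1}}+O(t^\infty).
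\]
We interpolate $H^{l+1}$ between $H^l$ and $H^{l+3/2}$, and absorb the higher norm at the cost of a power of $t$. Induction on $l$ then proves \eqref{claim}.

\medskip
\textbf{C. The limit.}
By Sobolev embedding, \eqref{claim} implies that the derivatives of $w$ of order at most $2n-2$ are $O(t^\infty)$ in $L^\infty$. For $n=3$ this improves \eqref{boot}, provided that $T$ is small. By continuity, $w$ exists and satisfies \eqref{boot} on an interval $(0,T]$ independent of $t_*$. Since $2n-2>n$, \eqref{claim} then holds on this interval for every $n$. By Duhamel's formula the same Sobolev bounds hold for $\partial_x^{-1}w$. As $t_*\to0$, a subsequence of $\partial_x^{-1}w$ converges in $C^\infty_{loc}$, and the limit has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We first compute the energy. By \eqref{app}, $\frac d{dt}\cH(\ua)=-\la\cE,\partial_t\ua\ra=O(t^\infty)$, uniformly in $s_0$ and $\varsigma$. Since $\cH(u)$ is conserved, Proposition~\ref{p:exact} gives
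\[
\cH(u)=\lim_{t\to0}\cH(\ua(t))=\cH(\ua(h_0^2))+O(1).
\]
The limit is uniform in $\varsigma$, and hence continuous in $\varsigma$. By \eqref{b-out} we have $\cH(\ua)=\cH(v)+O(h^{-6/5})$. Using $\partial_{|y|}=\Lambda^2(\partial_2-\frac{r'R}{2\Lambda}\partial_1)$, \eqref{close} and \eqref{lump}, we find
\[
\cH(v)=2\pi r\Lambda^3M\Big(\frac{r'^2}{8\Lambda^2}-\frac16+O(\ell^{-1})\Big),\qquad\frac{r'^2}{8\Lambda^2}=\frac16(1+2\dot\alpha)^2e^{4\alpha-2\beta}.
\]
So \eqref{free} yields
\[
\cH(u)=\frac{8\pi}3\rho_0M\,h_0^{-\frac54}\big(\varsigma+o(1)\big),\qquad s_0\to-\infty .
\]
For every sufficiently negative $s_0$ we can therefore choose $\varsigma\in[-1,1]$ with $\cH(u)=\cH_0$.

Let $u_*=q(0)$. The functions $\partial_x\phi_\sharp$ are dense in the axisymmetric subspace of $L^2$. By \eqref{free}, choosing first $\phi_\sharp$ and then $s_0$, we can arrange that $\|u_*-u_\sharp\|\le\epsilon$.

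It remains to read off the asymptotics. From \eqref{close} and the decay of $Q$ we have
\[
\|v-\cQ\|+h\|\partial_x(v-\cQ)\|+h^2\|v-\cQ\|_{L^\infty}\lesssim\ell^{-1},
\]
while $h\|q_x\|+h^2\|q\|_{L^\infty}\to0$ by \eqref{b-out}. Further, $\cQ\rightharpoonup0$ in $L^2$, and
\[
t\|\cQ\|_{L^\infty}\to8,\qquad h\|\partial_x\cQ\|\approx1,\qquad\|\cQ\|^2\to2\pi\rho_0M=256\sqrt3\,\pi^2 .
\]
The parameters satisfy $\Lambda\sim t^{-1/2}$, $r\sim\rho_0t^{1/2}$ and \eqref{sigma}. We decrease $T$ if necessary and pass to $u(T-t,-x,y)$. Since $Q$ is even in $z_1$, this preserves the form \eqref{ring}, with $\sigma$ changing sign. We obtain \eqref{rate}--\eqref{mass} for $m=1$. As $u_\sharp$, $\epsilon$ and $\cH_0$ were arbitrary, scaling gives the general case.
\end{proof}

\end{document}
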